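\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbf C}
\newcommand{\db}{\overline\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Complete families of strictly pseudoconvex CR structures
in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that all embeddable CR structures near a given compact,
embeddable, strictly pseudoconvex one are carried by real hypersurfaces
in a single finite-dimensional family of complex manifolds. In dimensions
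five and higher the parameter space is the Kuranishi space, and the
Kuranishi family is versal without any smoothness assumption. In dimension
three we also prove Lempert's conjecture that every embedding of the
boundary of a smooth Stein surface is stable.
\end{abstract}

\section{Introduction}

A basic problem in CR geometry is to describe the CR structures near a
given compact strictly pseudoconvex one. Moving a hypersurface $M$ inside
a complex manifold already changes its CR structure in infinitely many
ways. With a view to isolated singularities, Kuranishi \cite{Ku} proposed
to disregard these motions and to account for what remains by a
finite-dimensional family.

In dimensions seven and higher this program was developed by Akahori
\cite{Ak}, Miyajima, and Buchweitz and Millson \cite{BM}. In those
dimensions Miyajima \cite{Mi90,Mi92} also realized the Kuranishi family,
and other holomorphic families, by hypersurfaces in families of complex
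manifolds. Akahori, Garfield, and Lee \cite{AGL} constructed the Kuranishi
family in dimension five. In a different direction, Miyajima \cite{Mi99}
treated, in all dimensions, the families along which an embedding of $M$
in Euclidean space deforms.

The versality theorem of \cite{AGL} has two limitations. It assumes that
both the Kuranishi space and the base of the competing family are smooth.
(The extension to a singular base is announced there, but not proved.)
Moreover, it concerns only families that come from deforming a
neighborhood of $M$, and says nothing about an arbitrary CR structure
close to the given one.

In dimension three the first cohomology group is infinite-dimensional and
most structures are not embeddable, so a finite-dimensional description
can be sought only for the embeddable ones. Lempert \cite{Le94} proved
that embeddings in $\C^2$ are \emph{stable}: nearby embeddable structures
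have nearby embeddings. Catlin and Lempert \cite{CL} found unstable
embeddings in higher codimension. Lempert conjectured that all embeddings
are stable when $M$ bounds a Stein manifold; see \cite{LS}, where this is
proved along certain holomorphic families of Stein manifolds. Following
work with Henkin \cite{EH}, Epstein \cite{Ep12} bounded the number of CR
functions that can be lost in an embeddable deformation, and deduced that
embeddability is a closed condition.

The purpose of this paper is to prove the full analogue of Kuranishi's
completeness theorem. In every dimension, one finite-dimensional family of
complex manifolds contains every embeddable CR structure near $M$
(Theorem~\ref{thm:complete}). In dimensions five and higher its base is
the Kuranishi space, and both smoothness hypotheses of \cite{AGL} can be
dropped (Theorem~\ref{thm:versal}). In dimension three, every CR function
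that vanishes to a fixed order at the singular points of the Stein filling
is stable, which proves Lempert's conjecture (Theorem~\ref{thm:stable}).

In dimension five the obstruction space is infinite-dimensional. We get
around this by observing that only finitely many obstruction classes
matter, one for each generator of the ideal of the Kuranishi space. An
implicit function theorem and a Bianchi identity then replace the usual
power series argument. In dimension three we combine the theorems of
Epstein and Lempert just mentioned to show that the Stein fillings converge
away from the singular points. We then control them by the branch curve of
a projection to $\C^2$.

\section{Background and Notation}

Throughout, $M$ is a smooth, compact, connected, strictly pseudoconvex CR
manifold of dimension $2n-1\ge3$. We assume that it is \emph{embeddable}
in some $\C^m$, which is automatic for $n\ge3$ \cite{BdM}. Then $M$ is the
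smooth boundary of a unique normal Stein space $V$, its \emph{filling}, to
which CR functions extend \cite{HL}. It is also a real hypersurface in a
complex manifold $X$ \cite{Oh,Le95}. We put $\Theta=T^{1,0}X$, and write
$M_j\to M$ for a sequence of CR structures on the same manifold converging
in $C^\infty$.

We follow the notation of \cite{AGL}. A contact form, with Reeb field
$\xi$, gives $\C TM=T'\oplus{}^0T''$, where
$T'={}^0T'\oplus\C\xi\cong\Theta|_M$. The projections onto $T'$, ${}^0T''$
and $\C\xi$ are $\pi'$, $\pi''$ and $\pi_\xi$. The standard deformation
complex is $\cB^q=\Gamma(M,T'\otimes\Lambda^q({}^0T'')^*)$ with the
tangential operator $\db$, and $H^q(M)$ is its cohomology. A small
$\phi\in\cB^1$ defines the almost CR structure spanned by the vectors
$\ov Y_\phi=\ov Y+\phi(\ov Y)$, $\ov Y\in{}^0T''$. It is integrable when
\[
P(\phi)(\ov Y,\ov Z):=\pi'[\ov Y_\phi,\ov Z_\phi]
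-\phi\bigl(\pi''[\ov Y_\phi,\ov Z_\phi]\bigr)
\]
vanishes. We call vectors in ${}^0T'\oplus{}^0T''$, and forms killed by
$\pi_\xi$, \emph{horizontal}. For horizontal $\phi$ we have
$P(\phi)=\db\phi+R_2(\phi)$, where $R_2(\phi)$ is horizontal, is quadratic
in $\phi$, and involves one horizontal derivative \cite[\S3]{AGL}. If
$M_j\to M$, then by Gray's theorem we may assume, after diffeomorphisms
tending to the identity, that $M_j$ is given by a horizontal $\phi_j\to0$.

Let $\cS^l$ be the Folland--Stein space with $l$ horizontal derivatives in
$L^2$. We fix $k=2n+4$, so that $\cS^l$ is a Banach algebra of continuous
functions for $l\ge k-1$. For $n\ge3$ the Kohn Laplacian $\square$ on
$\cB^1$ has a smoothing harmonic projector $H$ of finite rank and a Neumann
operator $N\colon\cS^l\to\cS^{l+2}$, with $1=H+\square N=H+N\square$
\cite{FK,FS,Ta}. Hence $Q=\db N\db^*$ is a projection of $\cB^2$ onto
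$\db\cB^1$, bounded on $\cS^{k-1}$.

Parameter spaces are germs $(S,0)\subset(\C^e,0)$, defined by an ideal $J$
and possibly nonreduced. A \emph{holomorphic family} is smooth in $(x,s)$
and holomorphic in $s\in\C^e$ near $0$. The sign $\equiv$ means congruence
modulo $J$ for each $x$. We use two algebraic facts.
\begin{itemize}
\item[(D)] Let $g_1,\dots,g_r$ generate $J$, and let $F(s)$ be holomorphic
with values in a Fr\'echet space. If $\lambda(F(s))\in J$ for a separating
set of continuous functionals $\lambda$, then $F=\sum g_iF_i$ with
holomorphic $F_i$ valued in the same space.
\item[(N)] If the $g_i$ are minimal generators and $\sum g_iF_i=0$, then
$F_i(0)=0$ for all $i$.
\end{itemize}
For (D), apply the bounded linear operators of Grauert's division theorem
\cite{Gr} to the monomials in the Taylor series of $F$. Fact (N) is
Nakayama's lemma.

A \emph{deformation} $\cU\to S$ of $X$ near a compact set is a germ, along
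that set, of a smooth morphism with central fiber $X$. It is given by
charts $z_\alpha$ of $X$ and holomorphic transition functions
$\tau_{\alpha\beta}(z,s)$ that form a cocycle modulo $J$. A
\emph{family of CR structures over $S$} is a holomorphic family of
horizontal $\phi(s)$ with $\phi(0)=0$ and $P(\phi(s))\equiv0$. It is
\emph{realized in $\cU$} if there are holomorphic families $f_\alpha(x,s)$
with
\[
f_\alpha(x,0)=z_\alpha(x),\qquad
f_\alpha\equiv\tau_{\alpha\beta}(f_\beta,s),\qquad
\ov Y_{\phi(s)}f_\alpha\equiv0 .
\]

\section{The main theorems}

In this section we state our results. The first holds in all dimensions.

\begin{theorem}[Completeness]\label{thm:complete}
There are a complex manifold $X\supset M$, a finite-dimensional germ
$(T,0)$, and a deformation $\cX\to T$ of $X$ near $M$ with the following
property. If $M_j\to M$ and the $M_j$ are embeddable, then for large $j$
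there are points $t_j\in T$ and smooth CR embeddings
$f_j\colon M_j\to X_{t_j}$ such that $t_j\to0$ and, in the charts of $\cX$,
the $f_j$ tend to the inclusion in $C^\infty$.
\end{theorem}

Equivalently, all embeddable structures in a $C^\infty$ neighborhood of $M$
are induced by embeddings in fibers of $\cX$, close to the inclusion.

For $n\ge3$ we can identify $T$. Let $\phi(t)$, $t\in(\C^d,0)$, be a
holomorphic family of horizontal forms with $\phi(0)=0$. Let $T$ be defined
by the ideal $I$ of the coefficients of $P(\phi(t))$, and let
$g_1,\dots,g_r$ be minimal generators of $I$. We call $(\phi,T)$ a
\emph{Kuranishi family} if
\begin{itemize}
\item[(K1)] the forms $\partial\phi/\partial t_a(0)$ are closed and give a
basis of $H^1(M)$;
\item[(K2)] $P(\phi(t))=\sum g_i(t)P_i(t)$, with the $P_i(0)$ linearly
independent modulo $\db\cB^1$.
\end{itemize}
Note that (K1) gives $I\subset\fm^2$. We will see in
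Section~\ref{sec:family} that Kuranishi families exist, and that the family
of \cite[Theorem 7.1]{AGL} is one.

\begin{theorem}[Versality]\label{thm:versal}
Suppose that $\dim M\ge5$, that $M$ is a hypersurface in $X$, and that
$(\phi,T)$ is a Kuranishi family.
\begin{itemize}
\item[(a)] For every deformation $\cU\to S$ of $X$ near $M$, over any germ
$S$, there is a morphism $h\colon S\to T$ such that $\phi(h(s))$ is
realized in $\cU$. The differential of $h$ at $0$ is unique.
\item[(b)] The family $\phi$ is realized in a deformation $\cX\to T$ of $X$
near $M$ that has the property in Theorem~\ref{thm:complete}.
\item[(c)] Every family of CR structures, over any germ $S$, is realized in
the pullback of $\cX$ by a morphism $S\to T$.
\end{itemize}
\end{theorem}

For $\dim M=5$ and smooth $S$ and $T$, part (a) is the versality theorem
of \cite{AGL}. For $\dim M\ge7$, the assertions about holomorphic families
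overlap with \cite{Mi90,Mi92}.

\begin{theorem}[Stability]\label{thm:stable}
Suppose that $\dim M=3$, and let $\Sigma$ be the singular set of the
filling $V$. There is an integer $\mu$ with the following property. Let $h$
be a smooth CR function on $M$ whose extension to $V$ lies in $\fm_p^\mu$
for each $p\in\Sigma$. If $M_j\to M$ and the $M_j$ are embeddable, then $h$
is a $C^\infty$ limit of smooth CR functions on $M_j$.

In particular, if $M$ bounds a Stein manifold, then every CR embedding
$M\to\C^m$ is stable, and $T$ may be taken to be a point in
Theorem~\ref{thm:complete}.
\end{theorem}

In dimension three we do not claim that $T$ is minimal, or that every fiber
of $\cX$ contains an embeddable hypersurface.

\section{A family of CR structures}\label{sec:family}

In this section and the next two, $n\ge3$. We first need a regularity
lemma, which adapts Angenent's parameter trick \cite{An} to contact flows.
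Call a map between open sets in products of Folland--Stein and Euclidean
spaces \emph{admissible} if it is built from the following operations,
each used between spaces on which it is continuous:
\begin{itemize}
\item polynomials in horizontal vector fields with smooth coefficients;
\item the operators $H$ and $N$, and pairings with smooth sections;
\item substitution in functions that are smooth in $x$ and holomorphic in
the other variables.
\end{itemize}

\begin{lemma}\label{lem:reg}
Let $\mathcal F(u,p)$ be admissible, where $p\in\C^e$. Let $u(p)$ be a
continuous solution of $\mathcal F=0$ along which $\partial_u\mathcal F$ is
invertible. Then $u(p)(x)$ is smooth in $(x,p)$. If $M$, the contact form,
and all coefficients are real-analytic, then so is $u(p)(x)$.
\end{lemma}

\begin{proof}
In this proof ``regular'' means smooth or real-analytic, according to the
case. Choose regular contact vector fields $Z_a$ that span $TM$, and let
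$\psi_\tau=\exp\sum\tau_aZ_a$. Let $U_\tau$ be pullback by $\psi_\tau$,
lifted to the bundles by parallel transport for regular connections. Since
$\psi_\tau$ preserves the contact structure, $U_\tau$ is a strongly
continuous family of isomorphisms of each $\cS^l$.

If $D$ is a horizontal operator of order $i$, then so is
$U_\tau DU_\tau^{-1}$, with coefficients regular in $(x,\tau)$. It is
therefore a regular function of $\tau$ with values in the bounded operators
$\cS^{l+i}\to\cS^l$. The operators $U_\tau\square U_\tau^{-1}$ all have the
same spectrum. So the Riesz projection formula and the identity
$N=(\square+H)^{-1}-H$ show that the conjugates of $H$ and $N$ are regular
in $\tau$. The same is clear for pairings and substitutions.

Thus $U_\tau\mathcal F(U_\tau^{-1}u,p)$ is regular in $(u,p,\tau)$. Its
continuous solution $U_\tau u(p)$ is regular in $(p,\tau)$ by the implicit
function theorem. Now evaluate at a point $x$, and use the fact that
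$\tau\mapsto\psi_\tau(x)$ is a submersion.
\end{proof}

\begin{prop}\label{prop:kur}
A Kuranishi family exists. If $M$ and its contact form are real-analytic,
it can be chosen real-analytic in $(x,t)$.
\end{prop}

\begin{proof}
As in \cite[\S8]{AGL}, the restriction $\lambda$ of $\pi_\xi\db$ to
sections of ${}^0T'$ is the bundle isomorphism given by the Levi form. Put
$\Pi=1-\db\lambda^{-1}\pi_\xi$ on $\cB^1$. Then $\pi_\xi\Pi=0$ and
$\db\Pi=\db$.

Let $\beta\in\cS^{k-1}\cB^2$ be horizontal, and put
$\alpha=N\db^*\beta\in\cS^k$. The commutators of $\pi_\xi$ with $\db$ and
$\db^*$ have order zero, so $[\square,\pi_\xi]$ is horizontal of order one.
Since $\square\alpha=\db^*\beta$ and $\pi_\xi\beta=0$, we get
\[
\pi_\xi\alpha=N\bigl([\square,\pi_\xi]\alpha+[\pi_\xi,\db^*]\beta\bigr)
+H\pi_\xi\alpha\in\cS^{k+1}.
\]
Hence $G=\Pi N\db^*$ is an admissible map from horizontal $2$-forms of
class $\cS^{k-1}$ to horizontal $1$-forms of class $\cS^k$, and $\db G=Q$.

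Choose smooth forms $\eta_a$, real-analytic in the analytic case, such that
the $H\eta_a$ are a basis of the harmonic forms. The implicit function
theorem in $\cS^k$ solves
\[
\phi+GR_2(\phi)=\sum t_a\Pi H\eta_a ,
\]
and Lemma~\ref{lem:reg} gives the regularity of $\phi(t)$. Condition (K1)
is clear.

Applying $\db$ gives $P(\phi)=(1-Q)R_2(\phi)\in\ker Q$. By (D), we can
write $P(\phi)=\sum g_iP_i$ with $P_i(t)\in\ker Q$. The $P_i(0)$ are
linearly independent. Otherwise a linear change of generators would make
$P_r(0)=0$, so that $I=(g_1,\dots,g_{r-1})+\fm I$, contradicting
minimality. Since $\ker Q\cap\db\cB^1=0$, this proves (K2).
\end{proof}

The family of \cite{AGL} satisfies (K1) and (K2) for the same reasons. In
the notation of that paper, its tangent space is $\ker\db_1/\operatorname{im}D$.
This is $H^1(M)$, because $\Pi$ makes any closed form horizontal, and
$\operatorname{im}D$ consists of the horizontal exact forms. Further,
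$P(\phi(t))$ lies in the kernel of the projection $\db_1N\db_1^*L$. Again
by means of $\Pi$, the range of this projection contains every horizontal
exact $2$-form. So the last paragraph of the proof applies unchanged.

\section{Proof of versality}

We first encode a deformation $\cU\to S$ by a connection that is flat
modulo $J$. For $v\in\Theta_x$ small, choose $e_\alpha(x,v,s)\in\C^n$,
smooth in $x$ and holomorphic in $(v,s)$, such that
\[
e_\alpha\equiv\tau_{\alpha\beta}(e_\beta,s),\qquad
e_\alpha(x,v,0)=z_\alpha(x)+dz_\alpha(v)+O(|v|^2).
\]
Such maps are constructed one chart at a time. In each new chart, take a
convex combination, with a cutoff function of $x$, of the map already
defined and $z_\alpha(x)+dz_\alpha(v)$.

The $\Theta$-valued forms $(\partial_ve_\alpha)^{-1}de_\alpha$ on the total
space of $\Theta$ agree modulo $J$. A partition of unity on the base
patches them to a form $\vartheta$. In a coordinate frame,
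\[
\vartheta=dv+A(x,v,s),
\]
where $A$ is a $1$-form on the base. Write
$\partial_i=\partial/\partial v^i$. Then $A(x,0,0)=dz$, the forms
$\partial_iA(x,0,0)$ have type $(1,0)$, and
\begin{equation}\label{eq:curv}
d\vartheta=\Omega+\sum\vartheta^i\wedge\partial_iA,\qquad
\Omega=d_xA-\sum A^i\wedge\partial_iA .
\end{equation}
The curvature $\Omega$ is tensorial. It satisfies $\Omega\equiv0$, since
each system $de_\alpha=0$ is integrable.

For a small section $v$ of $\Theta|_M$ and a horizontal $\phi$, put
\[
\eta=v^*\vartheta,\qquad E(\phi,v,s)(\ov Y)=\eta(\ov Y_\phi).
\]
The maps $f_\alpha=e_\alpha(x,v(x),s)$ are CR for $\phi$ exactly when $E$
vanishes. Conversely, any holomorphic family of maps that reduces to the
inclusion at $s=0$ has this form modulo $J$: invert $e_\alpha$ and patch.
Only horizontal derivatives of $v$ occur in $E$. Hence $E$ is holomorphic
from a neighborhood of $0$ in $\cS^k\times\cS^{k+1}\times\C^e$ to $\cS^k$,
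and
\begin{equation}\label{eq:lin}
E=\db v+\phi+\sum s_a\kappa_a|_M+\text{higher order terms},\qquad
\kappa_a=\frac{\partial A}{\partial s_a}(x,0,0)^{0,1}.
\end{equation}

Pull \eqref{eq:curv} back by $v$ and evaluate it on
$\ov Y_\phi,\ov Z_\phi$. The left side becomes
\[
\ov Y_\phi E(\ov Z)-\ov Z_\phi E(\ov Y)
-E(\pi''[\ov Y_\phi,\ov Z_\phi])-\eta\bigl(P(\phi)(\ov Y,\ov Z)\bigr),
\]
and the last sum on the right is linear in $E$. We obtain the Bianchi
identity
\begin{equation}\label{eq:bianchi}
(\db+L)E=\Omega_\phi+\eta\circ P(\phi)\qquad\text{in }\cS^{k-1}\cB^2 .
\end{equation}
Here $\Omega_\phi(\ov Y,\ov Z)=\Omega(x,v,s)(\ov Y_\phi,\ov Z_\phi)$. The
bounded operator $L\colon\cS^k\to\cS^{k-1}$ depends holomorphically on
$(\phi,v,s)$ and vanishes at the origin.

\begin{lemma}[Key Lemma]\label{lem:key}
Let $E(p,v,t)\in\cS^k\cB^1$ be holomorphic near the origin, where $p$ lies
in a Banach space, $v\in\cS^{k+1}\cB^0$, and $t\in\C^d$. Suppose that
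$E(0,v,t)=\db v+\sum t_a\alpha_a$ to first order, where the $\alpha_a$ give
a basis of $H^1(M)$. Suppose also that
\[
(\db+L)E=\sum_{i=1}^r g_i(t)B_i+R,
\]
where $L\colon\cS^k\to\cS^{k-1}$ and $B_i,R\in\cS^{k-1}\cB^2$ are
holomorphic in $(p,v,t)$. Assume that $L(0)=0$, and that the $B_i(0)$ are
smooth and linearly independent modulo $\db\cB^1$. Then there are
holomorphic maps $v(p)$ and $t(p)$ vanishing at $0$, and a holomorphic
family of bounded operators $\Lambda(p)$, such that
\[
\bigl(E,g_1(t),\dots,g_r(t)\bigr)=\Lambda(p)R
\qquad\text{at }(p,v(p),t(p)).
\]
\end{lemma}

\begin{proof}
Consider the equations
\begin{equation}\label{eq:gauge}
v+\db^*N(E-\db v)=0,\qquad HE=0 .
\end{equation}
Their linearization in $(v,t)$ is invertible, so they determine $v(p)$ and
$t(p)$. The solution $v$ lies in the range of $\db^*N$, and so
$\db^*N\db v=v$. Therefore $\db^*NE=0$, and $E$ belongs to the closed
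subspace $\mathcal C=\{\alpha\in\cS^k\cB^1:\alpha=N\db^*\db\alpha\}$.

The map $(\alpha,c)\mapsto\beta=\db\alpha-\sum c_iB_i(0)$ on
$\mathcal C\oplus\C^r$ has a bounded left inverse. Indeed, the forms
$(1-Q)B_i(0)$ are independent, so $c$ is recovered from $(1-Q)\beta$, and
then $\alpha=N\db^*(\beta+\sum c_iB_i(0))$. By the Neumann series, the
nearby map $(\alpha,c)\mapsto(\db+L)\alpha-\sum c_iB_i$ has a left inverse
$\Lambda(p)$ that is holomorphic in $p$. Apply it with $\alpha=E$ and
$c_i=g_i(t)$.
\end{proof}

In our applications \eqref{eq:gauge} is admissible, once $HE=0$ is written
as finitely many pairings. So by Lemma~\ref{lem:reg}, $v$ is smooth,
jointly with any finite-dimensional parameters, whenever the data are.

\begin{proof}[Proof of Theorem~\ref{thm:versal}(a)]
Apply the Key Lemma to $E(\phi(t),v,s)$ with $p=s$. By \eqref{eq:bianchi}
we can take $B_i=\eta\circ P_i(t)$ and $R=\Omega_\phi$, and the hypotheses
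are then (K1) and (K2). Since $\Omega\equiv0$, fact (D) and the lemma give
$E\equiv0$ and $g_i(t(s))\in J$. Thus $h(s)=t(s)$ is a morphism $S\to T$,
and $e_\alpha(x,v(x,s),s)$ realizes $\phi(h(s))$.

For any realization and any tangent vector $\sigma$ to $S$ at $0$,
\eqref{eq:lin} gives
\begin{equation}\label{eq:ks}
[d\phi(dh(\sigma))]=-\Bigl[\sum\sigma_a\kappa_a|_M\Bigr]
\qquad\text{in }H^1(M).
\end{equation}
By (K1), this determines $dh$.
\end{proof}

We now exchange the roles of the two families. Let $\cX\to T$ be a
deformation whose base has ideal $I\subset\fm^2$, with minimal generators
$g_i$. Using (D), write $\Omega=\sum g_i\Omega_i$, and put
$o_i=\Omega_i(x,0,0)^{0,2}$.

The forms $\kappa_a$ and $o_i$ are $\db$-closed on $X$. For $\kappa_a$,
take the $(0,2)$ part of the equation $\partial\Omega/\partial t_a=0$ at
$v=t=0$. For $o_i$, differentiate \eqref{eq:curv} to get
\[
d_x\Omega=\sum_l\bigl(A^l\wedge\partial_l\Omega
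-\Omega^l\wedge\partial_lA\bigr).
\]
By (N), the same equation holds for each $\Omega_i$ at $t=0$, and its
$(0,3)$ part at $v=0$ is $\db o_i=0$.

We say that $\cX$, with its connection, is \emph{of Kuranishi type along
$M$} if the $\kappa_a|_M$ give a basis of $H^1(M)$ and the $o_i|_M$ are
linearly independent in $H^2(M)$.

\begin{prop}\label{prop:complete}
If $\cX\to T$ is of Kuranishi type along $M$, then it has the property in
Theorem~\ref{thm:complete} and the property in
Theorem~\ref{thm:versal}(c).
\end{prop}

\begin{proof}
Apply the Key Lemma to $E(\phi,v,t)$, where now $p=\phi$ ranges over all
small horizontal forms of class $\cS^k$. Take $B_i=(\Omega_i)_\phi$ and
$R=\eta\circ P(\phi)$.

If $\phi$ is smooth and integrable, then $R=0$. Hence $t(\phi)\in T$ and
$E=0$, so $v(\phi)$ defines a smooth CR embedding in $X_{t(\phi)}$. We can
also solve \eqref{eq:gauge} with any $l>k$ in place of $k$, and near $0$
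the solutions coincide by uniqueness. So $\phi_j\to0$ in $C^\infty$ implies
$v(\phi_j)\to0$ in $C^\infty$.

If $\phi(s)$ is a family of CR structures over $S$, then $R\equiv0$. Hence
$E\equiv0$ and $g_i(t(\phi(s)))\in J$, as required.
\end{proof}

\section{A family of complex manifolds}

To finish the proof of Theorem~\ref{thm:versal}, we need a deformation of
Kuranishi type along $M$. We construct one along a nearby real-analytic
hypersurface and then extend it outward.

Let $\rho$ be a strictly plurisubharmonic defining function of $M$, without
critical points near $M$. After a small perturbation supported away from
$M$, we may assume that $\rho$ is real-analytic near a level set
$M_0=\{\rho=c_0\}$, with $c_0<0$. Put $W=\{c_0\le\rho\le0\}$.

\begin{lemma}\label{lem:coh}
We have $\dim H^1(M_0)=\dim H^1(M)$. If a closed $\Theta$-valued
$(0,q)$-form on $W$, with $q=1$ or $2$, restricts to an exact form on $M$,
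then it restricts to an exact form on $M_0$.
\end{lemma}

\begin{proof}
After resolving the singularities of the filling, $M_0$ and $M$ bound
strictly pseudoconvex manifolds $D_0\Subset D_1$, with
$W=\ov D_1\setminus D_0$. Let $H^q(\ov D)$ be the Dolbeault cohomology of
$\Theta$-valued forms smooth on $\ov D$. Let $H^q_0(\ov D)$ be that of the
forms vanishing to infinite order on $\partial D$, which we call flat. We
use three classical facts.
\begin{itemize}
\item The quotient complex computes $H^q(\partial D)$ \cite{AH}.
\item For any holomorphic bundle, restriction
$H^q(\ov D_1)\to H^q(\ov D_0)$ is bijective for $q\ge1$ and has $L^2$-dense
range for $q=0$ \cite[\S3.4]{Ho}.
\item Integration embeds $H^q_0(\ov D)$ in the dual of
$H^{n-q}(\ov D,K\otimes\Theta^*)$ for $1\le q\le n$, and is onto for $q<n$
\cite[Chapter 5]{FK}. Here $K$ is the canonical bundle.
\end{itemize}
It follows that extension by zero, $H^q_0(\ov D_0)\to H^q_0(\ov D_1)$, is
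bijective for $1\le q<n$ and injective for $q=n$. Consequently, for
$q=1,2$, the maps $H^q_0(\ov D)\to H^q(\ov D)$ for the two domains are
isomorphic. The long exact sequence gives the first assertion.

Let $\beta$ be as in the second assertion. After subtracting an exact form,
we may assume that $\beta$ is flat along $M$. Extend it smoothly to
$\ov D_1$. Then $\db\beta$ is a flat form on $\ov D_0$ whose class vanishes
in $H^{q+1}_0(\ov D_1)$. By injectivity, we can change the extension so
that $\db\beta=0$. By surjectivity in degree $q$, the form $\beta$ is then
cohomologous to a form supported in $\ov D_0$. So it is exact on $W$.
\end{proof}

\begin{prop}\label{prop:ambient}
There is a deformation of $X$ near $M$ that is of Kuranishi type along $M$.
\end{prop}

\begin{proof}
{\sc Construction near $M_0$.} Let $(\phi^0,T^0)$ be a real-analytic
Kuranishi family of $M_0$, with ideal $I$. The complexification of $M_0$
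has local coordinates $(z,w)\in\C^n\times\C^{n-1}$, where $z$ is a chart of
$X$ and the $\partial/\partial w^\beta$ span ${}^0T''$. The structure
$\phi^0(t)$ is spanned by holomorphic vector fields
\[
\frac{\partial}{\partial w^\beta}
+\sum_i a^i_\beta(z,w,t)\frac{\partial}{\partial z^i},
\qquad a^i_\beta(z,w,0)=0,
\]
which commute modulo $I$. Their flows give first integrals modulo $I$,
\[
\zeta(z,w,t)\in\C^n,\qquad \zeta(z,0,t)=\zeta(z,w,0)=z .
\]
Every first integral is congruent to a unique holomorphic function of
$(\zeta,t)$ modulo $I$. The functions that relate the $\zeta$ of different
charts therefore form a cocycle modulo $I$. They define a deformation
$\cX^0\to T^0$ near $M_0$, and the maps $\zeta|_{M_0}$ realize $\phi^0$ in
it.

{\sc Extension to $W$.} We use convex bumps, as in \cite{AG}. The
deformation is defined near $\{a\le\rho\le c_0\}$ for some $a<c_0$. Choose
finitely many functions $\chi_\nu\ge0$, with sum $1$ near $W$, supported in
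coordinate balls $B_\nu\Subset\{\rho>a\}$. Choose $\epsilon>0$ so that all
the functions $\rho_\nu=\rho-\epsilon(\chi_1+\dots+\chi_\nu)$ are strictly
plurisubharmonic. For $c_0\le c\le0$ put
$C_\nu=\{\rho\ge a,\ \rho_\nu\le c\}$.

Suppose the deformation is defined near $C_{\nu-1}$. The set
$C_{\nu-1}\cap\ov B_\nu$ has a basis of Stein neighborhoods in $X$. By
Siu's theorem \cite{Si}, each of these has a Stein neighborhood in the
total space, to which the coordinates of $B_\nu$ extend by Cartan's
Theorem~B. So the deformation is trivial near $C_{\nu-1}\cap\ov B_\nu$.
Gluing on the trivial deformation near $C_\nu\cap\ov B_\nu$ extends it to
$C_\nu$. Running through all $\nu$ raises $c$ to $\min(c+\epsilon,0)$, so
finitely many repetitions extend $\cX^0$ to a neighborhood of $W$.

{\sc The type.} Choose a connection near $W$. The realization of $\phi^0$
is given by a family $v(t)$ of sections on $M_0$ with $v(0)=0$ and
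$E(\phi^0(t),v(t),t)=\sum g_iE_i$. By \eqref{eq:lin}, and by
\eqref{eq:bianchi} together with (N), we have on $M_0$
\[
\db\,\frac{\partial v}{\partial t_a}(0)
+\frac{\partial\phi^0}{\partial t_a}(0)+\kappa_a=0,
\qquad
\db E_i(0)=o_i+P_i(0).
\]
By (K1) and (K2), $\cX^0$ is of Kuranishi type along $M_0$. By
Lemma~\ref{lem:coh}, it is of Kuranishi type along $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:versal}(b) and (c)]
Part (a), applied to $\cX^0$, gives $h\colon T^0\to T$.
Proposition~\ref{prop:complete} gives $h'\colon T\to T^0$ such that $\phi$
is realized in $\cX=h'^*\cX^0$. By \eqref{eq:ks}, the differentials of $h$
and $h'$ are mutually inverse. So each composite is an automorphism of
$(\C^d,0)$ whose pullback maps the relevant ideal into itself. By the
ascending chain condition it maps that ideal onto itself. Hence $h'$ is an
isomorphism, and $\cX$ inherits the properties in
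Proposition~\ref{prop:complete}.
\end{proof}

This also proves Theorem~\ref{thm:complete} for $\dim M\ge5$.

\section{Proof of stability}\label{sec:stable}

From now on $\dim M=3$. We will use the following three theorems.
\begin{itemize}
\item[(E)] (Epstein \cite[Theorem 1]{Ep12}, based on \cite{Ep98,Ep08}.)
There is an integer $k_0$ such that, for every sufficiently small
embeddable horizontal deformation $M'$ of $M$, the Szeg\H o projection
$\mathsf S$ of $M$ maps the $L^2$ CR functions of $M'$ onto a subspace of
codimension at most $k_0$ in those of $M$.
\item[(L1)] (Lempert \cite{Le94}.) If $\Gamma\subset\C^2$ is a compact
strictly pseudoconvex hypersurface and $\Gamma_j\to\Gamma$ are embeddable,
then for large $j$ there are CR embeddings $\Gamma_j\to\C^2$ tending to the
inclusion in $C^\infty$.
\item[(L2)] (Lempert \cite{Le95}.) The closure $\ov V=V\cup M$ can be
realized as a compact domain in an affine algebraic surface $Y$. We may
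take $Y$ irreducible and normal.
\end{itemize}
Put $\mu=k_0^2+k_0+1$. Let $M_j\to M$ be embeddable, given by horizontal
$\phi_j$, with fillings $V_j$. Call a CR function on $M$ \emph{stable} if
it is a $C^\infty$ limit of smooth CR functions on $M_j$. Neither $\mu$ nor
the family of Section~\ref{sec:three} depends on the sequence. It therefore
suffices to prove our assertions for a subsequence, and we pass to
subsequences freely.

Embed a slightly larger Stein domain $V^+\supset\ov V$ as a closed
subvariety of $\C^m$, with $\ov V$ polynomially convex.

\begin{lemma}\label{lem:ideal}
Along a subsequence, there is an ideal $\fc\subset\C[z_1,\dots,z_m]$ of
codimension at most $k_0^2+k_0$ whose elements are stable.
\end{lemma}

\begin{proof}
The partial inverse $\mathsf K$ of $\db_b$ on $M$ satisfies
$\mathsf K\db_b=1-\mathsf S$ and gains one Folland--Stein derivative (see
\cite{Ep98}). An $L^2$ CR function $h_j$ on $M_j$ satisfies
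\[
(1+\mathsf K\phi_j\partial_b)h_j=\mathsf Sh_j ,
\]
and the operator on the left tends to the identity in norm on every
$\cS^l$. Suppose that $\mathsf Sh_j\to h$ in $C^\infty$. Then, for each
$l$, the $h_j$ eventually lie in $\cS^l$ and converge there to $h$. On
$M_j$ the smooth CR functions are dense in those of class $\cS^l$, by the
regularity of the Szeg\H o projection. So $h$ is stable.

For each degree $D$, the polynomials of degree at most $D$ that restrict to
some $\mathsf Sh_j$ form a subspace of codimension at most $k_0$, by (E).
Along a subsequence these subspaces converge for every $D$, and the limits
consist of stable polynomials. Thus the algebra $\mathcal A$ of stable
polynomials has codimension at most $k_0$. Let $\fc$ be the kernel of the
map $\mathcal A\to\operatorname{End}(\C[z]/\mathcal A)$ given by
multiplication.
\end{proof}

Intersect $\fc$ with the ideal of $\Sigma$, and let $Z\supset\Sigma$ be its
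finite zero set. We still have $\fm_p^\mu\subset\fc\,\cO_{\C^m,p}$ for
every $p$. The algebra $\C+\fc$ is finitely generated. Generators in $\fc$
define a finite map $F\colon\C^m\to\C^{m'}$ with $F^{-1}(0)=Z$. It is an
injective immersion off $Z$, because $z_i=cz_i/c$ for $c\in\fc$. Since $F$
is stable, there are holomorphic maps $F_j\colon\ov V_j\to\C^{m'}$ with
$F_j|_M\to F|_M$ in $C^\infty$.

\begin{prop}\label{prop:conv}
There are smooth embeddings $\iota_j$ into $\ov V_j$, equal to the identity
on $M$ and defined on open sets that exhaust $\ov V\setminus\Sigma$, with
the following properties.
\begin{itemize}
\item[(i)] The pulled-back complex structures and the maps $F_j\iota_j$
converge to the complex structure of $\ov V$ and to $F$, in $C^\infty$ on
compact subsets of $\ov V\setminus\Sigma$.
\item[(ii)] If $B$ is a small ball in $V$ about $p\in\Sigma$, then
$\iota_j(\partial B)$ bounds a normal Stein space $B_j\subset V_j$. These
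spaces and the image of $\iota_j$ cover $\ov V_j$.
\end{itemize}
\end{prop}

\begin{proof}
{\sc Convergence off $Z$.} A nonzero point in the polynomial hull of $F(M)$
has the form $F(y)$, with $c(y)\ne0$ for some $c\in\fc$. For any polynomial
$h$, the function $ch^\nu$ is a polynomial in $F$, so
$|c(y)h(y)^\nu|\le\sup_M|ch^\nu|$. Letting $\nu\to\infty$ gives
$y\in\ov V$. Since polynomial hulls are upper semicontinuous, the maximum
principle shows that
\begin{equation}\label{eq:hull}
F_j(\ov V_j)\text{ eventually lies in any neighborhood of }
F(\ov V)\cup\{0\}.
\end{equation}

Let $p\in\ov V\setminus Z$. In suitable linear coordinates, choose a small
product of balls $U=U'\times U''\subset\C^2\times\C^{m'-2}$ about $F(p)$,
with $0\notin\ov U$, in which $F(V^+)$ is the graph of a map
$\ov{U'}\to U''$. Let $\ell$ be the projection to $\C^2$. By
\eqref{eq:hull}, the map $\ell F_j\colon F_j^{-1}(U)\to U'$ is proper for
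large $j$.

Suppose first that $p\in M$. Then $\ell F_j$ embeds $M\cap F_j^{-1}(U)$ as
a hypersurface $\Gamma_j$ that divides $U'$ into two sides. At points of
$M$ it is a local diffeomorphism onto the closed inner (pseudoconvex) side.
Its fibers are finite, since $V_j$ is Stein, so it is open on the interior.
By \eqref{eq:hull} it omits a point of the outer side, and by properness it
omits that whole side. By openness, no interior point maps to $\Gamma_j$.
Hence points on the inner side near $\Gamma_j$ have just one preimage. So
$\ell F_j$ has degree one, and is a diffeomorphism onto the closed inner
side, biholomorphic in the interior.

The maps $F_j\circ(\ell F_j)^{-1}$ have boundary values that converge in
$C^\infty$. By the Cauchy--Riemann equations, all their derivatives
converge along $\Gamma_j$. By the maximum principle on small discs attached
to $\Gamma_j$, the derivatives converge on a fixed one-sided neighborhood
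as well.

If $p\in V$, take $\ov U$ disjoint from $F(M)$. Then $\ell F_j$ is a finite
cover of $U'$. Call $p$ good if near $F(p)$, for large $j$, the map $F_j$
is an embedding onto a graph converging to that of $F$. If $F^{-1}(U)$
contains a good point of $V$, then by \eqref{eq:hull} the cover has degree
one, and $p$ is good. So the good points are open and closed in the
connected set $V\setminus Z$, and there are some near $M$. Thus all points
are good.

Over compact subsets of $\ov V\setminus Z$, the composite of $F_j$ with the
normal projection to $F(V^+)$ and with $F^{-1}$ is now an embedding. Its
restriction to $M$ tends to the identity. Inverting it, and correcting by
diffeomorphisms that tend to the identity, gives $\iota_j$ off $Z$.

{\sc Removal of $Z\setminus\Sigma$.} For $p\in Z\cap\ov V$, choose small
domains $D_p\subset V$ with disjoint closures and connected, smooth,
strictly pseudoconvex boundaries, such that $\ov D_p$ is a neighborhood of
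$p$ in $\ov V$. If $p\notin\Sigma$, take $D_p$ strictly convex in local
coordinates. This is possible also for $p\in M$, and then $\partial D_p$
coincides with $M$ near $p$.

In every case $\iota_j$, extended by the identity on $M$, embeds
$\partial D_p$ in $\ov V_j$. The induced CR structures are embeddable and
converge to that of $\partial D_p$. The complement of
$\iota_j(\ov V\setminus\bigcup\ov D_p)$ is a compact normal space with
smooth strictly pseudoconvex boundary $\bigcup\iota_j(\partial D_p)$, and
it contains no compact curves. Each of its components has connected
boundary, because locally constant boundary functions extend
holomorphically. So it is the disjoint union of the fillings $\ov D_{p,j}$
of the $\iota_j(\partial D_p)$. This proves (ii).

Let $p\notin\Sigma$. By (L1), there are CR embeddings
$\zeta_j\colon\iota_j(\partial D_p)\to\C^2$ tending to the coordinate map.
By uniqueness of fillings, $\zeta_j$ extends to an isomorphism of
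$\ov D_{p,j}$ with a closed domain in $\C^2$. The argument with attached
discs shows that $\zeta_j\iota_j$ converges in $C^\infty$ on a neighborhood
of $\ov{\partial D_p\setminus M}$ in $\ov D_p$. So we can choose
diffeomorphisms $\theta_j\colon\ov D_p\to\zeta_j(\ov D_{p,j})$, tending to
the identity, that agree with $\zeta_j\iota_j$ on $\partial D_p$ and near
$\ov{\partial D_p\setminus M}$. Redefine $\iota_j=\zeta_j^{-1}\theta_j$ on
$\ov D_p$. The maps $F_j\zeta_j^{-1}$ converge because their boundary
values do. This proves (i).
\end{proof}

We now say that objects on $\ov V_j$ \emph{converge} if their pullbacks by
$\iota_j$ converge in $C^\infty$ on compact subsets of
$\ov V\setminus\Sigma$. By the maximum principle, convergent holomorphic
functions are also uniformly controlled on the $B_j$. We write $K$ for the
canonical bundle of the smooth part.

For a finite map $\pi$ to $\C^2$, let $w=\pi^*(dx\wedge dy)$. Its zero
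divisor is the ramification divisor, and the direct image of that divisor
is the \emph{branch divisor}.

\begin{lemma}\label{lem:branch}
Let $B\Subset V$ be open, with $\partial B\cap\Sigma=\emptyset$, and let
$\pi_j\to\pi$ be holomorphic maps to $\C^2$ defined near $\ov B$. Let
$\Delta=\Delta'\times\Delta''$ be a bidisc with
$\pi(\partial B)\cap\ov\Delta=\emptyset$. Suppose that $\pi$ maps
$B\cap\Sigma$ to the center, and that its branch divisor misses
$\ov{\Delta'}\times\partial\Delta''$. Then, over $\Delta$, the branch
divisors of $\pi_j$ and $\pi$ have Weierstrass polynomials
$\delta_j\to\delta$, and the sections $\delta_j(\pi_j)/w_j^2$ of $K^{-2}$
are holomorphic and converge.
\end{lemma}

\begin{proof}
For large $j$, $\pi_j$ is a finite cover over a neighborhood of
$\ov\Delta$. Away from the center these covers converge smoothly, so their
branch divisors converge there. Hence the Weierstrass polynomials exist and
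have a fixed degree. Their coefficients converge on $\partial\Delta'$, and
therefore on $\Delta'$.

Along a ramification curve of index $e\ge2$, the form $w_j$ vanishes to
order $e-1$, while $\delta_j(\pi_j)$ vanishes to order at least
$e(e-1)\ge2(e-1)$. So the quotients are holomorphic. They converge off
$\{w=0\}$, and hence across it by the maximum principle.
\end{proof}

The next lemma gives a uniform estimate, although the spaces $B_j$ may
degenerate.

\begin{lemma}\label{lem:dbar}
Let $\nu\ge0$, and let $C\subset\ov V\setminus\Sigma$ be compact. Suppose
that $\alpha_j\to0$ are smooth $\db$-closed $K^{-\nu}$-valued $(0,1)$-forms
supported in $\iota_j(C)$. Then for large $j$ there are smooth sections
$\beta_j\to0$, on the smooth part of $\ov V_j$, with
$\db\beta_j=\alpha_j$.
\end{lemma}

\begin{proof}
We first construct convergent K\"ahler metrics. Start with $|F_j|^2$. Add a
small fixed multiple of $\chi|z|^2$, transported by $\iota_j$, where $\chi$
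is a cutoff function equal to $1$ near $Z\setminus\Sigma$ and to $0$ near
$\Sigma$. Then add a sufficiently small multiple, depending on $j$, of a
strictly plurisubharmonic function on $\ov V_j$. We obtain convergent
potentials $\psi_j$ such that the $\omega_j=i\partial\db\psi_j$, and their
limit, are positive.

Next we construct metrics on $K^{-1}$. Let $p\in\Sigma$. Choose a linear
map $\ell_0\colon\C^{m'}\to\C^2$ such that $\ell_0F$ is finite at $p$. For
suitable fixed $B$ and $\Delta$, Lemma~\ref{lem:branch} applies to
$\ell F_j\to\ell F$ for all $\ell$ near $\ell_0$. If $x\ne p$ is near $p$,
Sard's theorem shows that for generic such $\ell$ the fiber of $\ell F$
through $x$ is unramified and misses $p$. Then $\delta(\ell F(x))\ne0$. So
for finitely many choices of $\ell$, the functions $\delta(\ell F)$ have no
common zero in a punctured neighborhood of $p$.

Let $\sigma_{i,j}$ be the corresponding sections of $K^{-2}$ on $B_j$, for
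a smaller ball $B$. Their common zeros lie in an analytic set that misses
$\partial B_j$, and so are finite in number. The condition
$\sum_i|\sigma_{i,j}|^2=1$ defines a metric of semipositive curvature on
$K^{-1}$. Patch these metrics, near the $\partial B_j$, with convergent
metrics on the rest of $\ov V_j$. Multiply by $e^{-c\psi_j}$, with $c$
large and independent of $j$. The resulting metrics converge and have
curvature at least $\omega_j$.

Remove from $V_j$ its singular points and these common zeros. What remains
carries a complete K\"ahler metric, since it is a closed submanifold of the
complement of a finite set in a Euclidean space. Regard $K^{-\nu}$-valued
forms as $(2,\cdot)$-forms with values in $K^{-\nu-1}$. By the
H\"ormander--Demailly theorem \cite[Th\'eor\`eme 4.1]{De}, every closed
$L^2$ form $\alpha$ of type $(2,1)$ is $\db\beta$ with
$\|\beta\|\le\|\alpha\|$.

The minimal solution for $\alpha_j$ is therefore $\beta_j=\db^*\gamma_j$,
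where $\db\gamma_j=0$ and $\|\gamma_j\|\le\|\alpha_j\|\to0$. Thus
$\gamma_j$ solves the $\db$-Neumann problem with right side $\alpha_j$.
Interior elliptic estimates and Kohn's local estimates at the boundary
\cite[Chapter 2]{FK} hold uniformly on compact subsets of
$\ov V\setminus\Sigma$, because all the data converge in $C^\infty$ there.
Hence $\beta_j\to0$. Finally, $\beta_j$ is holomorphic near the deleted
points, so it extends across the smooth ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $p\in\Sigma$. The germ of $h$ at $p$ is the restriction of an element
of $\fc\,\cO_{\C^m,p}$. Since $F$ is finite, $\cO_{\C^m,p}$ is generated as
a module over $\cO_{\C^{m'},0}$ by polynomials. The product of a polynomial
with an element of $\fc$ is a polynomial in $F$. Hence $h=h_p\circ F$ near
$p$, for some function $h_p$ holomorphic near $0$.

Use cutoff functions to patch the functions $h_p\circ F_j$ on the $B_j$
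with $h\circ\iota_j^{-1}$. We get $\tilde h_j\to h$, with
$\db\tilde h_j\to0$ supported in a fixed compact subset of
$\ov V\setminus\Sigma$. By Lemma~\ref{lem:dbar} with $\nu=0$, there are
holomorphic functions $\tilde h_j-\beta_j\to h$. So $h$ is stable.

If $\Sigma=\emptyset$, then all CR functions are stable, and hence so are
all embeddings. Apply this to $M\subset V^+\subset\C^m$, and compose with a
holomorphic retraction of a neighborhood of $V^+$ onto $V^+$. This embeds
$M_j$ in $V^+$, close to the inclusion.
\end{proof}

\section{Proof of completeness in dimension three}\label{sec:three}

We first construct the family. Let $\mathfrak a\subset\C[Y]$ be the ideal
of functions that lie in $\fm_p^\mu$ for all $p\in\Sigma$. Generators of
$\C+\mathfrak a$, chosen in $\mathfrak a$, define a finite map of $Y$ that
is an embedding off $\Sigma$. Let $\pi\colon Y\to\C^2$ be its composite
with a generic linear projection.

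Then $\pi$ is finite and its branch divisor is reduced. Indeed, the
preimage of a generic line is a smooth curve, and a generic linear function
on that curve has nondegenerate critical points with distinct values. Let
$g(x,y)$ be an equation of the branch divisor. In suitable linear
coordinates $g$ is monic in $y$, so that
\[
\Lambda=\{g=\partial_yg=0\}
\]
is finite. A normal cover branched along a smooth curve is smooth. Hence
$\pi(\Sigma)\subset\Lambda$, and at a ramification point not over
$\Lambda$, the surface $Y$ has coordinates $(x,s)$ with $s^2=g\circ\pi$.
Thus $u=g(\pi)/w^2$ is a holomorphic section of $K^{-2}$ that does not
vanish at such points.

We may assume that $M\cap\pi^{-1}(\Lambda)=\emptyset$. To arrange this,
move $\ov V$ slightly by the flow of a holomorphic vector field on $Y$ that
vanishes on $\Sigma$ and is transverse to $M$ at the points of this finite
set.

Let $X$ be the smooth part of $Y$. Let $T$ be a finite-dimensional vector
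space of polynomials that maps onto $\C[x,y]/(g,(\partial_yg)^2)$, and put
$g^t=g+t$ for $t\in T$. Define $\cX\to(T,0)$ near $M$ by two kinds of
charts.
\begin{itemize}
\item Near an unramified point of $M$, use the coordinates $(x,y,t)$.
\item Near a ramification point, use the manifold $\{s^2=g^t(x,y)\}$, which
has coordinates $(x,s,t)$.
\end{itemize}
Glue the charts by the unique identifications over $\C^2\times T$ that
extend those of $X$. Uniqueness gives the cocycle condition.

\begin{proof}[Proof of Theorem~\ref{thm:complete} for $\dim M=3$]
By the proof of Theorem~\ref{thm:stable}, there are holomorphic maps
$\pi_j=(x_j,y_j)\colon\ov V_j\to\C^2$ converging to $\pi$. Put
$w_j=dx_j\wedge dy_j$. We will modify $\pi_j$ so that it lifts to a fiber
of $\cX$.

{\sc Choice of $t_j$.} Choose a small bidisc $\Delta_a$ about each
$a\in\Lambda$. Apply Lemma~\ref{lem:branch} near each
$p\in V\cap\pi^{-1}(a)$, obtaining $\delta_{p,j}\to\delta_p$. The product
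of the $\delta_p$ divides $g$. So on $\Delta_a$ the functions
\[
\gamma_j=g\prod_p\frac{\delta_{p,j}}{\delta_p}
\]
are holomorphic and tend to $g$, and $w_j^2$ divides $\gamma_j(\pi_j)$ near
each such $p$.

Let $\mathcal H=\bigoplus_aH^\infty(\Delta_a)$. The map
\[
T\oplus\mathcal H\oplus\mathcal H\to\mathcal H,\qquad
(t,A,B)\mapsto t-Ag-B(\partial_yg)^2
\]
is onto. Indeed, the ideal $(g,(\partial_yg)^2)$ of $\cO(\ov\Delta_a)$
contains powers of both coordinates centered at $a$, and modulo these
powers every bounded holomorphic function is a polynomial. For large $j$,
the same map with $\gamma_j$ in place of $g$ then has a uniformly bounded
right inverse. Applying it to $\gamma_j-g$, we get $t_j,A_j,B_j\to0$ with
\[
g^{t_j}=(1+A_j)\gamma_j+B_j(\partial_y\gamma_j)^2 .
\]
Differentiating, we see that on smaller bidiscs $\partial_yg^{t_j}$ is
congruent modulo $\gamma_j$ to $(1+o(1))\partial_y\gamma_j$. Therefore
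$g^{t_j}$ is congruent modulo $\gamma_j$ to $o(1)(\partial_yg^{t_j})^2$,
where $o(1)$ denotes holomorphic functions tending uniformly to zero.

Put $b_j=(\partial_yg^{t_j})(\pi_j)$. We have shown that, near each point
of $V\cap\pi^{-1}(\Lambda)$, the equation
\begin{equation}\label{eq:div}
g^{t_j}(\pi_j)=c_jb_j^2+u_jw_j^2
\end{equation}
has holomorphic solutions with $c_j\to0$. The maximum principle then gives
$u_j\to u$.

{\sc A global solution of \eqref{eq:div}.} We use the Koszul complex. Off
$\pi^{-1}(\Lambda)$, the limits of $b_j$ and $w_j$ have no common zero.
Transport $u$ to smooth sections $\hat u_j\to u$, and put
$\epsilon_j=g^{t_j}(\pi_j)-\hat u_jw_j^2$, so that $\epsilon_j\to0$. Using
convergent metrics on $K$, we can write
\[
\epsilon_j=\frac{\epsilon_j\ov b_j^{\,2}}{|b_j|^4+|w_j|^4}\,b_j^2
+\frac{\epsilon_j\ov w_j^{\,2}}{|b_j|^4+|w_j|^4}\,w_j^2 .
\]
This gives smooth solutions of \eqref{eq:div} off $\pi^{-1}(\Lambda)$.
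Patching them with the local holomorphic ones, we obtain global smooth
solutions $\tilde c_j\to0$ and $\tilde u_j\to u$ that are holomorphic near
$\pi^{-1}(\Lambda)$. The forms
\[
\alpha_j=\db\tilde c_j/w_j^2=-\db\tilde u_j/b_j^2
\]
are smooth and closed, vanish near $\pi^{-1}(\Lambda)$, and tend to zero.
Solve $\db\beta_j=\alpha_j$ by Lemma~\ref{lem:dbar} with $\nu=2$. Then
$c_j=\tilde c_j-w_j^2\beta_j$ and $u_j=\tilde u_j+b_j^2\beta_j$ are
holomorphic, satisfy \eqref{eq:div}, and converge to $0$ and $u$ smoothly
up to $M$.

{\sc The embedding.} We remove the term $c_jb_j^2$ as in Tougeron's
implicit function theorem \cite{To}. With $b=\partial_yg^t(x,y)$, Taylor's
formula gives
\[
g^t(x,y+b\lambda)=g^t(x,y)+b^2\bigl(\lambda+\lambda^2q(x,y,t,\lambda)\bigr)
\]
for a polynomial $q$. For small $c$ and bounded $(x,y,t)$, the equation
$c+\lambda+\lambda^2q=0$ has a holomorphic solution $\lambda(c,x,y,t)$ that
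vanishes at $c=0$. Put
\[
\pi_j'=\bigl(x_j,\ y_j+b_j\lambda(c_j,x_j,y_j,t_j)\bigr).
\]
These are CR maps on $M_j$, they converge to $\pi$, and
$g^{t_j}(\pi_j')=u_jw_j^2$.

In charts of the first kind, define $f_j=(\pi_j',t_j)$. In charts of the
second kind, $u$ does not vanish, and we define $f_j=(\pi_j',s_j,t_j)$ with
$s_j=w_j\sqrt{u_j}$. Here the square root is chosen so that $s_j\to s$.
These local maps all lift $\pi_j'$ and converge to the inclusion. So, after
a slight shrinking of the charts, they agree on overlaps for large $j$.
They define CR maps $f_j\colon M_j\to X_{t_j}$ that tend to the inclusion
in $C^\infty$, and are therefore embeddings.
\end{proof}

\end{document}
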